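\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{enumitem}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathcal O}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Av}{\mathcal M_\varepsilon}
\DeclareMathOperator{\diver}{div}

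\begin{document}
\title{Global Well-posedness and the Critical Growth Exponent for Stochastic Reaction--Diffusion Systems with Mass Control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deterministic reaction--diffusion systems that preserve positivity and control the total mass have global classical solutions when the reactions are quadratic, and can blow up when they grow faster. We study these systems under multiplicative It\^o noise on smooth bounded domains and on the torus, where we also allow a H\"older continuous transport noise. For quadratic reactions and noise of linear growth, we prove global existence and pathwise uniqueness in every dimension and for arbitrary diffusion coefficients. No entropy, coercivity or triangular structure is assumed. The result holds for all reactions of growth order $h<h_*=1+2/(d-\alpha_*)$, where $\alpha_*$ is the anomalous exponent of Barenblatt's equation associated with the extreme diffusion coefficients. It also holds for a range of superlinear noises. For every $h>h_*$ we construct a system in the class that blows up. This identifies the critical growth exponent, also in the deterministic case. The proof compares a self-similar potential of the total density with a scalar stochastic differential equation, on time intervals determined by the amplitude of the solution.
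\end{abstract}

\section{Introduction}\label{sec:intro}

Many systems $\partial_tu_i=D_i\Delta u_i+f_i(u)$ from chemistry and population dynamics have two properties in common: solutions stay nonnegative, and $\sum_if_i$ grows at most linearly from above. These properties bound the total mass. Whether they also bound the solution depends on the growth of the $f_i$, on the dimension and on the diffusion coefficients; see the survey \cite{Pierre}. Pierre and Schmitt \cite{PS1} found the first examples of blow-up. For quadratic reactions, global existence in all dimensions was proved by Kanel' \cite{Kanel} on $\R^d$ under mass conservation, by Caputo, Goudon and Vasseur \cite{CGV} and Souplet \cite{Souplet} under an entropy condition, and by Fellner, Morgan and Tang \cite{FMT} under mass control alone. The last result allows growth of order $2+\epsilon$ for a small $\epsilon$. Higher orders are admissible when the $D_i$ are close to each other \cite{CDF}. In the other direction, every order above $2$ permits blow-up if the dimension is large and the $D_i$ are suitably chosen \cite{PS2}.

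We consider the stochastic system
\begin{equation}\label{eq:model}
\mathrm du_i=\bigl[D_i\Delta u_i+\diver(A\nabla u_i)+f_i(t,x,u)\bigr]\dd t
+\sum_{k\ge1}\bigl[b_k\cdot\nabla u_i+g_{ik}(t,x,u)\bigr]\dd W^k_t,
\end{equation}
for $i=1,\dots,N$, on the torus or on a smooth bounded domain with Neumann conditions. The $W^k$ are independent Brownian motions. The divergence-free fields $b_k$, which we include on the torus, describe a turbulent fluid carrying the reactants. The matrix $A=\frac12\sum_kb_k\otimes b_k$ gives the Stratonovich correction of this transport.

Much less is known for \eqref{eq:model}. Agresti and Veraar developed the local theory \cite{AV1}. They proved global well-posedness under coercivity conditions and for particular models in low dimensions \cite{AV2}. Leocata and Vovelle \cite{LV} treated a quadratic system in dimension two. Milesis and Salins \cite{MS} allow superlinear reactions and spatially singular covariances, but require a triangular control of mass. Agresti \cite{Ag} and Agresti, Kniely and Tang \cite{AKT} showed that a suitably chosen transport noise delays or prevents blow-up with high probability. To our knowledge, two questions have remained open.
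\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item Does the quadratic theorem survive a general multiplicative noise of linear growth, in particular when $d\ge3$?
\item For a given dimension and given $D_i$, which growth order separates global existence from blow-up, with or without noise?
\end{enumerate}

We answer both. The critical order is
\[
h_*=1+\frac2{d-\alpha_*}>2,
\]
where $\alpha_*\in(d-2,d]$ is determined by an ordinary differential equation and depends only on $d$ and $\max_iD_i/\min_iD_i$. Below $h_*$, system \eqref{eq:model} is almost surely global for every It\^o noise of linear growth and every admissible transport noise. Above $h_*$, blow-up occurs for some system without noise. The number $h_*$ is finite as soon as two diffusion coefficients differ, and for $d\ge2$ it tends to $2$ as their ratio grows.

The method comes from the work of Chen and Zhang \cite{CZ} on Keller--Segel systems with superlinear noise. They dominate the density by a scalar stochastic differential equation driven by the same Brownian motion. They then stop at an amplitude $L$ and split time at a negative power of $L$, so that a crude polynomial H\"older estimate costs almost nothing. In \eqref{eq:model} the densities admit no useful pointwise comparison, because the reactions cancel only in the sum and the $D_i$ differ. We apply the comparison instead to a signal
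\[
m(t,y)=\int\phi(t_1-t+\varepsilon,x,y)\Bigl(1+\sum_iu_i(t,x)\Bigr)\dd x
\]
generated by the total density. The kernel $\phi$ is a supersolution for all the diffusion coefficients at once, up to an integrable error. It has a singularity $|x-y|^{-\alpha}$ with $\alpha$ close to $\alpha_*$, which is stronger than the Newtonian one. We show that $\|m\|_p^p$ lies below the solution of
\[
\mathrm dU=a(t)U\dd t+U\sum_k\eta_k(t)\dd W^k_t,
\]
where the integral of $a$ is bounded independently of $L$ and $\varepsilon$. This controls all time scales above $\varepsilon\simeq L^{1-h}$. On shorter scales, diffusion dominates a reaction of order $h$.

Several other ingredients are classical. The exponent $\alpha_*$ is, up to normalization, the anomalous exponent of Barenblatt's equation, studied by Kamin, Peletier and V\'azquez \cite{KPV}; see \cite{AT} for general fully nonlinear equations. The duality between mass control and equations in nondivergence form underlies \cite{PS1,Pierre}. The principle that a weak subcritical bound on the total density controls quadratic terms is used in \cite{Kanel,CGV,FMT}. The transport terms are handled by commutators of DiPerna--Lions type \cite{DL}, and our blow-up examples have the form used by Pierre and Schmitt.

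Section~\ref{sec:setting} contains the assumptions and the results, and Section~\ref{sec:local} the local theory and the kernel. The scalar comparison is proved in Section~\ref{sec:comparison}, global existence in Section~\ref{sec:global}, and blow-up in Section~\ref{sec:blowup}. Appendix~\ref{app:ode} analyzes the profile equation, and Appendix~\ref{app:local} constructs the local solution.

\section{Main results}\label{sec:setting}
\subsection{Setting and solutions}
Let $d\ge1$. We treat two cases together:
\begin{itemize}[leftmargin=10mm]
\item[(T)] $\D=\T^d=(\R/2\pi\mathbb Z)^d$, and $|x-y|$ is the distance on the torus;
\item[(N)] $\D\subset\R^d$ is a bounded $C^\infty$ domain with outer normal $\nu$, and the boundary conditions are of homogeneous Neumann type.
\end{itemize}
The $W^k$ are independent real Brownian motions relative to a filtration $(\mathcal F_t)$ satisfying the usual conditions. Let $D_1,\dots,D_N>0$, and put
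\[
D_-=\min_iD_i,\qquad D_+=\max_iD_i.
\]
We write $\|\cdot\|_p$ for the norm of $L^p(\D)$, $\|u\|_\infty=\max_i\|u_i\|_\infty$, and $|u|=\sum_iu_i$ for $u\in\R_+^N=[0,\infty)^N$. The initial datum $u^0\in W^{1,\infty}(\D;\R_+^N)$ is deterministic.

The functions $f_i$ and $g_i=(g_{ik})_k$ are Borel maps from $[0,\infty)\times\D\times\R_+^N$ to $\R$ and $\ell^2$, respectively. We assume the following, for some $K_0>0$.
\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item\label{H1} $f_i$ and $g_i$ are Lipschitz in $u$ on bounded sets, uniformly in $(t,x)$. If $u_i=0$, then $f_i(t,x,u)\ge0$ and $g_i(t,x,u)=0$.
\item\label{H2} $\sum_if_i(t,x,u)\le K_0(1+|u|)$.
\item\label{H3} For some exponents $r\ge1$ and $h\ge2r-1$,
\[
|f_i(t,x,u)|\le K_0(1+|u|)^h,\qquad \|g_i(t,x,u)\|_{\ell^2}\le K_0(1+|u|)^r.
\]
\item\label{H4} In case (N), all $b_k$ vanish. In case (T), $(b_k)_k\in C^\theta(\T^d;\ell^2(\R^d))$ for some $\theta\in(0,\frac12]$, each $b_k$ is divergence free, and $A=\frac12\sum_kb_k\otimes b_k$ is Lipschitz.
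\end{enumerate}
Positive weights in \ref{H2} can be removed by rescaling the $u_i$. The relation $h\ge2r-1$ can be arranged by increasing $h$. Assumption \ref{H4} covers Lipschitz divergence-free families $(b_k)$, as well as the rough Kraichnan fields, for which $A$ is constant.

\begin{definition}[Local solution]
A \emph{local solution} of \eqref{eq:model} consists of a stopping time $\zeta>0$ and an adapted process $u$ with paths in
\[
C\bigl([0,\zeta);C(\overline\D;\R_+^N)\bigr)\cap L^2_{\rm loc}\bigl([0,\zeta);H^1(\D;\R^N)\bigr)
\]
such that, for every $i$ and $\psi\in H^1(\D)$, almost surely for all $t<\zeta$,
\begin{align}\label{eq:weak}
\langle u_i(t)-u_i^0,\psi\rangle
={}&\int_0^t\bigl[-\langle(D_iI+A)\nabla u_i,\nabla\psi\rangle+\langle f_i(\cdot,u),\psi\rangle\bigr]\dd t'\notag\\
&+\sum_k\int_0^t\langle b_k\cdot\nabla u_i+g_{ik}(\cdot,u),\psi\rangle\dd W^k_{t'}.
\end{align}
The It\^o integrals are defined by localization. The solution is \emph{global} if $\Prob(\zeta=\infty)=1$.
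\end{definition}

\subsection{The critical exponent}
Put $H(\xi)=\max\{\xi/D_-,\xi/D_+\}$. For $\alpha>0$, let $\Phi_\alpha$ be the solution on $[0,\infty)$ of
\begin{equation}\label{eq:ode}
\Phi''+\frac{d-1}\rho\,\Phi'=-\frac12H(\alpha\Phi+\rho\Phi'),\qquad\Phi(0)=1,\quad\Phi'(0)=0.
\end{equation}
This equation says that $P(s,x)=s^{-\alpha/2}\Phi_\alpha(|x|/\sqrt s)$ solves Barenblatt's equation
\begin{equation}\label{eq:barenblatt}
\partial_sP=\max\{D_-\Delta P,\,D_+\Delta P\},\qquad s>0,\quad x\in\R^d.
\end{equation}
Define
\begin{equation}\label{eq:critical}
\alpha_*=\sup\{\alpha>0:\Phi_\alpha>0\text{ on }[0,\infty)\},\qquad
h_*=1+\frac2{d-\alpha_*},
\end{equation}
with $h_*=\infty$ if $\alpha_*=d$.

\begin{proposition}\label{prop:alpha}
The number $\alpha_*$ depends only on $d$ and $D_+/D_-$, and has the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $dD_-/D_+\le\alpha_*\le d$, and $\alpha_*<d$ whenever $D_-<D_+$.
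\item $\alpha_*>(d-2)_+$. Hence $h_*>2$ in every dimension, and $h_*>3$ if $d=1$.
\item $\alpha_*\to(d-2)_+$ as $D_+/D_-\to\infty$.
\end{enumerate}
\end{proposition}

\subsection{Global well-posedness}
\begin{theorem}[Global well-posedness]\label{thm:global}
Assume \ref{H1}--\ref{H4} and
\begin{equation}\label{eq:subcritical}
\kappa_*:=\frac{(d-\alpha_*)(h-1)}2+\alpha_*(r-1)<1.
\end{equation}
Then \eqref{eq:model} has a pathwise unique global nonnegative solution. For $T<\infty$, $0<\lambda<1-\kappa_*$ and all large $L$,
\begin{equation}\label{eq:tail}
\Prob\Bigl(\sup_{t\le T}\|u(t)\|_\infty\ge L\Bigr)\le C_{T,\lambda}L^{-\lambda}.
\end{equation}
If $r=1$, condition \eqref{eq:subcritical} reads $h<h_*$, and
\begin{equation}\label{eq:moments}
\E\sup_{t\le T}\|u(t)\|_\infty^q<\infty\qquad\text{for all }T,q\in(0,\infty).
\end{equation}
\end{theorem}

\begin{corollary}[Quadratic systems]\label{cor:quadratic}
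Let $d\ge1$ and $D_1,\dots,D_N>0$ be arbitrary, and assume \ref{H1}--\ref{H4} with $h=2$ and $r=1$. Then \eqref{eq:model} is globally well-posed and \eqref{eq:moments} holds. Global well-posedness also holds in the following cases:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $d=1$, $h=3$ and $r<2$;
\item $d=2$, $h=2$ and $r<3/2$;
\item $d\ge3$, $h=2$ and $r<1+(\alpha_*+2-d)/(2\alpha_*)$.
\end{enumerate}
\end{corollary}

The corollary applies to the reversible reaction $f_1=f_2=-f_3=-f_4=u_3u_4-u_1u_2$. It also applies to Lotka--Volterra systems $f_i=u_i(c_i+\sum_jc_{ij}u_j)$ with $(c_{ij})$ skew-symmetric.

\subsection{Blow-up}
\begin{theorem}[Blow-up for $h>h_*$]\label{thm:blowup}
Let $D_1=D_-<D_+=D_2$, $h>h_*$ and $T>0$. In either case {\rm(T)} or {\rm(N)}, there are bounded Borel functions $\gamma_1,\gamma_2$ with $\gamma_1+\gamma_2\le0$, and smooth positive initial data, for which the solution of
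\begin{equation}\label{eq:example}
\partial_tu_i=D_i\Delta u_i+\gamma_i(t,x)(u_1u_2)^{h/2},\qquad i=1,2,
\end{equation}
satisfies $\|u(t)\|_\infty\to\infty$ as $t\uparrow T$.

In case {\rm(T)}, blow-up also occurs for a deterministic system of $2d+3$ species with diffusion coefficients in $\{D_-,D_+\}$, whose reactions depend only on $u$, satisfy \ref{H1} and \ref{H3}, and have sum zero.
\end{theorem}

By Proposition~\ref{prop:alpha}(iii), every order $h>2$ permits blow-up in every dimension $d\ge2$ once $D_+/D_-$ is large. For cubic reactions in dimension three, the critical ratio is about $4.51$; see Remark~\ref{rem:cubic}.

\begin{remark}[Scope]
We do not decide the endpoint $h=h_*$, and we do not claim that \eqref{eq:subcritical} is optimal when $r>1$. The proof uses that all species are transported by the same fields $b_k$. It does not cover the spatially singular covariances allowed in \cite{MS}.
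\end{remark}

\section{Local well-posedness and preliminary estimates}\label{sec:local}
In Sections~\ref{sec:local}--\ref{sec:global} we fix
\[
T<\infty,\qquad 0<\alpha<\alpha_*,\qquad p>4(d+2).
\]
Positive constants $c,C$ may depend on these numbers and on the data of the problem. They never depend on the parameters $L$, $K$, $\varepsilon$, $t_1$ introduced below.

\subsection{The linear equation}
We use the following known regularity result.

\begin{lemma}\label{lem:linear}
Assume \ref{H4}. Let $D>0$ and $w^0\in W^{1,\infty}(\D)$. Let $F$ and $G=(G_k)$ be predictable fields with $|F|+\|G\|_{\ell^2}\le B$ for a constant $B$. The variational solution of
\[
\mathrm dw=[D\Delta w+\diver(A\nabla w)+F]\dd t+\sum_k[b_k\cdot\nabla w+G_k]\dd W^k_t,\qquad w(0)=w^0,
\]
has paths in $C([0,T];C^{1/4}(\overline\D))$, and
\[
\E\sup_{t\le T}\|w(t)\|_{C^{1/4}}^p\le C\bigl(\|w^0\|_{W^{1,\infty}}+B\bigr)^p.
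\]
\end{lemma}

In case (T) the coefficients are H\"older continuous, and the parabolicity condition holds because $(DI+A)-\frac12\sum_kb_k\otimes b_k=DI$. Stochastic maximal $L^p$-regularity in $W^{-1,p}$ \cite{AV3}, the periodic version of Krylov's theory \cite{Kr99}, therefore bounds $w$ in $L^p(\Omega;C([0,T];B^{1-2/p}_{p,p}))$. This Besov space embeds into $C^{1/4}$. In case (N) there is no transport term, and the lemma follows from heat semigroup estimates and the factorization method; see \cite{DPZ} and \cite[Lemma~3.1]{CZ}.

\subsection{Local well-posedness}
For $L>\max\{1,\|u^0\|_\infty\}$, let $\pi_L$ be the projection of $\R^N$ onto $[0,L]^N$. The \emph{truncated system} is \eqref{eq:model} with the coefficients
\[
f_i^L=f_i(t,x,\pi_Lu),\qquad g_i^L=g_i(t,x,\pi_Lu).
\]

\begin{proposition}\label{prop:local}
The truncated system has a unique variational solution $u^L$ on $[0,\infty)$. It is nonnegative and continuous, and
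\begin{equation}\label{eq:holder}
\E\sup_{t\le T}\|u^L(t)\|_{C^{1/4}}^p\le CL^{hp}.
\end{equation}
The stopping times $\tau_L=\inf\{t\ge0:\|u^L(t)\|_\infty\ge L\}$ increase to a limit $\zeta$. Setting $u=u^L$ up to time $\tau_L$ defines a local solution of \eqref{eq:model} with lifetime $\zeta$, and every local solution is a restriction of it.
\end{proposition}

We prove this in Appendix~\ref{app:local}. Our task is to estimate $\Prob(\tau_L\le T)$, so until the proof of Theorem~\ref{thm:global} we write $u$ for $u^L$. Put
\[
z=1+\sum_{i=1}^Nu_i,\qquad \bar g_k=\sum_{i=1}^Ng_{ik}^L.
\]
Since $1+|\pi_Lu|\le\min\{z,(N+1)L\}$, assumptions \ref{H2} and \ref{H3} give
\begin{equation}\label{eq:truncated}
\sum_if_i^L\le K_0z,\qquad |f_i^L|\le CL^{h-1}z,\qquad \|g_i^L\|_{\ell^2}\le CL^{r-1}z.
\end{equation}

\subsection{Mass control}
Let $M(t)=\|z(t)\|_1$. For $K>\max\{1,M(0)\}$, set $\sigma_K=\inf\{t\ge0:M(t)\ge K\}$.

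\begin{lemma}\label{lem:mass}
We have $\Prob(\sigma_K\le T)\le C/K$. If $r=1$, then $\Prob(\sigma_K\le T)\le C_qK^{-q}$ for every $q\ge2$.
\end{lemma}
\begin{proof}
Take $\psi=1$ in \eqref{eq:weak}. The diffusion and transport terms vanish, so
\[
\mathrm dM=\int_\D\sum_if_i^L\dd x\dd t+\sum_k\int_\D\bar g_k\dd x\dd W^k_t.
\]
By \eqref{eq:truncated}, $e^{-K_0t}M(t)$ is a nonnegative supermartingale. If $r=1$, then $\mathrm d[M]_t\le CM^2\dd t$, and $e^{-C_qt}M(t)^q$ is a nonnegative supermartingale for large $C_q$. The maximal inequality gives both claims.
\end{proof}

\subsection{The signal kernel}
The next lemma is proved in Appendix~\ref{app:ode}.

\begin{lemma}\label{lem:profile}
For $0<\alpha<\alpha_*$, the function $P(s,x)=s^{-\alpha/2}\Phi_\alpha(|x|/\sqrt s)$ belongs to $C^2((0,\infty)\times\R^d)$ and satisfies
\begin{gather}
c(s+|x|^2)^{-\alpha/2}\le P(s,x)\le C(s+|x|^2)^{-\alpha/2},\label{eq:P-size}\\
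|\nabla^jP(s,x)|\le C(s+|x|^2)^{-j/2}P(s,x),\qquad j=1,2.\label{eq:P-derivatives}
\end{gather}
\end{lemma}

We now adapt $P$ to $\D$.

\begin{lemma}\label{lem:kernel}
There is a positive Borel function $\phi(s,x,y)$ on $(0,2]\times\overline\D\times\D$, of class $C^2$ in $(s,x)$, such that
\begin{gather}
D\Delta_x\phi-\partial_s\phi\le Cs^{-1/2}\phi\qquad\text{for all }D\in[D_-,D_+],\label{eq:super}\\
\phi\le Cs^{-\alpha/2},\qquad\int_\D\phi\dd x\le C,\qquad
\phi\ge cs^{-\alpha/2}\ \text{ if }|x-y|\le\sqrt s.\label{eq:kernel-size}
\end{gather}
In case {\rm(N)}, $\partial_\nu\phi\ge0$ for $x\in\partial\D$. In case {\rm(T)}, $\phi(s,x,y)=\varphi_s(y-x)$, where
\begin{equation}\label{eq:kernel-derivatives}
|\nabla^j\varphi_s(\xi)|\le C(s+|\xi|^2)^{-j/2}\varphi_s(\xi),\qquad j=1,2.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Case} (T). Take a smooth $\chi:\R^d\to[0,1]$ that equals $1$ on $B_1$ and is supported in $B_2$. Extend $\varphi_s=1+\chi P(s,\cdot)$ periodically from $[-\pi,\pi]^d$. By Lemma~\ref{lem:profile}, every term containing a derivative of $\chi$ is bounded by $C\le C\varphi_s$. The assertions follow from \eqref{eq:barenblatt}, Lemma~\ref{lem:profile} and $\alpha<d$.

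\emph{Case} (N). Fix a small $\ell_0>0$. If $\operatorname{dist}(y,\partial\D)\le\ell_0$, let $\bar y$ be the nearest boundary point and put $y^*=2\bar y-y$. Otherwise put $y^*=y$. Let
\[
F(s,x)=P(s,x-y)+P(s,x-y^*).
\]
We claim that $|\partial_\nu F|\le C_0F$ on $\partial\D$, uniformly in $s$ and $y$.

Let $x\in\partial\D$ and $\ell=|x-y|$. If $\operatorname{dist}(y,\partial\D)>\ell_0$ or $\ell\ge4\ell_0$, then both $y$ and $y^*$ are at distance at least $\ell_0$ from $x$, and \eqref{eq:P-derivatives} proves the claim. In the remaining case, let $n=\nu(\bar y)$, and let $\hat x$ be the mirror image of $x$ in the tangent plane at $\bar y$. Since $|x-\bar y|\le2\ell$ and the boundary is smooth,
\[
|\nu(x)-n|\le C\ell,\qquad|\hat x-x|\le C\ell^2\le\ell/2
\]
if $\ell_0$ is small enough. In particular, $|x-y^*|=|\hat x-y|\ge\ell/2$. Radial symmetry gives
\[
n\cdot\nabla F(s,x)=n\cdot\bigl[\nabla P(s,x-y)-\nabla P(s,\hat x-y)\bigr].
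\]
The mean value theorem and Lemma~\ref{lem:profile} now yield
\[
|\partial_\nu F|\le C\ell^2(s+\ell^2)^{-(\alpha+2)/2}+C\ell(s+\ell^2)^{-(\alpha+1)/2}\le C_0F.
\]

Choose $\psi\in C^\infty(\overline\D)$ with $\partial_\nu\psi=1$, and set $\phi=e^{C_0\psi(x)}F$. Then $\partial_\nu\phi\ge0$. Since $D\Delta F\le\partial_sF$ by \eqref{eq:barenblatt},
\[
D\Delta_x\phi-\partial_s\phi\le C(|\nabla F|+F)\le Cs^{-1/2}\phi.
\]
Finally, \eqref{eq:kernel-size} follows from \eqref{eq:P-size} and $\alpha<d$.
\end{proof}

\section{Scalar comparison}\label{sec:comparison}
Fix $t_1\in[0,T]$ and $\varepsilon\in(0,1]$, and put
\[
\delta=L^{2-2r}\le1,\qquad t_0=(t_1-\delta)_+.
\]
Thus $\delta$ is the time scale of the It\^o noise at amplitude $L$. For $t\in[t_0,t_1]$, write $s=t_1-t+\varepsilon\in(0,2]$ and define
\[
m(t,y)=\int_\D\phi(s,x,y)z(t,x)\dd x,\qquad Y(t)=\int_\D m(t,y)^p\dd y>0.
\]

\begin{proposition}[Scalar domination]\label{prop:comparison}
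There are a constant $C$ and a bounded predictable $\ell^2$-valued process $\eta$ such that, with
\[
a(t)=C\bigl(s^{\theta-1}+(\delta s)^{-1/2}+\delta^{-1}\bigr),
\]
the solution of
\begin{equation}\label{eq:scalar}
\mathrm dU=a(t)U\dd t+U\sum_k\eta_k(t)\dd W^k_t,\qquad U(t_0)=Y(t_0),
\end{equation}
satisfies $Y\le U$ on $[t_0,t_1]$. Here we take $\theta=\frac12$ in case {\rm(N)}. Consequently,
\begin{equation}\label{eq:conditional}
\E[Y(t_1)\mid\mathcal F_{t_0}]\le CY(t_0).
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the equation for the signal.}
Regard the constant $1$ in $z$ as a species $u_{N+1}$ with diffusion coefficient $D_-$, no reaction and no noise. Test the equation for each species with $\phi(s,\cdot,y)$ and add. This gives
\begin{equation}\label{eq:m}
\mathrm dm=(J+J_A)\dd t+\sum_k(V_k+G_k)\dd W^k_t,
\end{equation}
where $G_k=\int_\D\phi\,\bar g_k\dd x$ and
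\[
J=\sum_{i=1}^{N+1}\Bigl[\int_\D u_i(D_i\Delta_x\phi-\partial_s\phi)\dd x-D_i\int_{\partial\D}u_i\,\partial_\nu\phi\Bigr]+\int_\D\phi\sum_{i=1}^Nf_i^L\dd x.
\]
In case (N), $J_A=V_k=0$. In case (T) there is no boundary term, and
\begin{align*}
J_A(y)&=\int_\D\bigl[A(x):\nabla^2\varphi_s(y-x)-\diver A(x)\cdot\nabla\varphi_s(y-x)\bigr]z(x)\dd x,\\
V_k(y)&=\int_\D b_k(x)\cdot\nabla\varphi_s(y-x)\,z(x)\dd x.
\end{align*}
Lemma~\ref{lem:kernel} and \eqref{eq:truncated} imply
\begin{equation}\label{eq:JG}
J\le Cs^{-1/2}m,\qquad\|G\|_{\ell^2}\le C\delta^{-1/2}m.
\end{equation}
For fixed $\varepsilon$ and $L$, all coefficients in \eqref{eq:m} are bounded by a multiple of $\|z\|_\infty$. We may therefore apply It\^o's formula for each $y$ and integrate, using the stochastic Fubini theorem:
\begin{align}\label{eq:Y}
\mathrm dY={}&\Bigl[p\int_\D m^{p-1}(J+J_A)\dd y+\frac{p(p-1)}2\int_\D m^{p-2}\|V+G\|_{\ell^2}^2\dd y\Bigr]\dd t\notag\\
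&+p\sum_k\int_\D m^{p-1}(V_k+G_k)\dd y\dd W^k_t.
\end{align}

\emph{Step 2: cancellation of the transport terms.}
Put $R_k=V_k+G_k-b_k\cdot\nabla m$. In case (N), $R=G$, and this step is not needed. In case (T),
\[
R_k(y)=G_k(y)+\int_\D\bigl(b_k(x)-b_k(y)\bigr)\cdot\nabla\varphi_s(y-x)\,z(x)\dd x.
\]
By \ref{H4}, \eqref{eq:truncated} and \eqref{eq:kernel-derivatives},
\begin{equation}\label{eq:R}
\|R\|_{\ell^2}^2\le C(s^{\theta-1}+\delta^{-1})m^2,\qquad
\Bigl|\sum_kb_k\cdot\nabla G_k\Bigr|\le C(\delta s)^{-1/2}m.
\end{equation}
Since $\sum_k(b_k\cdot\nabla m)^2=2A\nabla m\cdot\nabla m$, we have
\[
\|V+G\|_{\ell^2}^2=\|R\|_{\ell^2}^2+2\nabla m\cdot\Bigl[\sum_kb_k(V_k+G_k)-A\nabla m\Bigr].
\]
The functions $V$ and $G$ belong to $C^1(\T^d;\ell^2)$, the $b_k$ are divergence free, and $A\nabla m$ is Lipschitz. Integration by parts therefore turns the drift in \eqref{eq:Y} into
\begin{equation}\label{eq:drift}
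p\int_\D m^{p-1}\Bigl(J+\mathcal E-\sum_kb_k\cdot\nabla G_k\Bigr)\dd y+\frac{p(p-1)}2\int_\D m^{p-2}\|R\|_{\ell^2}^2\dd y,
\end{equation}
where $\mathcal E=J_A+\diver(A\nabla m)-\sum_kb_k\cdot\nabla V_k$. Writing out these three terms gives
\begin{align*}
\mathcal E(y)={}&\frac12\int_\D\sum_k\bigl(b_k(x)-b_k(y)\bigr)^{\otimes2}:\nabla^2\varphi_s(y-x)\,z(x)\dd x\\
&+\int_\D\bigl(\diver A(y)-\diver A(x)\bigr)\cdot\nabla\varphi_s(y-x)\,z(x)\dd x.
\end{align*}
Hence \ref{H4} and \eqref{eq:kernel-derivatives} yield
\begin{equation}\label{eq:commutator}
|\mathcal E|\le C(s^{\theta-1}+s^{-1/2})m.
\end{equation}
Moreover, $\int_\D m^{p-1}b_k\cdot\nabla m\dd y=0$. Thus $V_k+G_k$ can be replaced by $R_k$ in the martingale part of \eqref{eq:Y}.

\emph{Step 3: comparison.}
We have $s^{-1/2}\le Cs^{\theta-1}$ on $(0,2]$. In both cases, \eqref{eq:JG}--\eqref{eq:commutator} therefore give
\[
\mathrm dY=\tilde a(t)Y\dd t+Y\sum_k\eta_k\dd W^k_t,\qquad
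\tilde a\le a,\qquad\eta_k=\frac pY\int_\D m^{p-1}R_k\dd y,
\]
and $\|\eta\|_{\ell^2}^2\le C(\varepsilon^{\theta-1}+\delta^{-1})$. It follows that
\[
Y(t)=U(t)\exp\Bigl(\int_{t_0}^t(\tilde a-a)\dd t'\Bigr)\le U(t).
\]
The stochastic exponential of $\sum_k\int\eta_k\dd W^k$ is a martingale, and $a$ is deterministic. Since $s\ge t_1-t$ and $t_1-t_0\le\delta\le1$,
\[
\int_{t_0}^{t_1}a(t)\dd t\le C(\theta^{-1}\delta^\theta+2+1)\le C.
\]
This proves \eqref{eq:conditional}.
\end{proof}

\section{Global existence}\label{sec:global}
\subsection{Stopped estimates}
For $0<\varepsilon\le1$, define the local average
\[
\Av w(y)=\varepsilon^{-d/2}\int_{\{x\in\D:\,|x-y|<\sqrt\varepsilon\}}w(x)\dd x.
\]
The set of integration has measure at least $c\varepsilon^{d/2}$. In particular, $\Av z\ge c$.

\begin{lemma}[Long scales]\label{lem:long}
For $t_1\in[0,T]$ and $0<\varepsilon\le1$,
\[
\E\bigl[\ind_{\{t_1\le\sigma_K\}}\|\Av z(t_1)\|_p^p\bigr]\le C\bigl(K\,\varepsilon^{-(d-\alpha)/2}L^{\alpha(r-1)}\bigr)^p.
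\]
\end{lemma}
\begin{proof}
We use the three bounds in \eqref{eq:kernel-size}. If $t_0=0$, then $m(t_0,y)\le C\|z(0)\|_\infty$. If $t_0>0$, then $s\ge\delta$ at time $t_0$, so $m(t_0,y)\le C\delta^{-\alpha/2}M(t_0)$. In both cases,
\[
Y(t_0)\le C\bigl(KL^{\alpha(r-1)}\bigr)^p\qquad\text{on }\{t_0\le\sigma_K\}.
\]
This event belongs to $\mathcal F_{t_0}$ and contains $\{t_1\le\sigma_K\}$. At time $t_1$ we have $s=\varepsilon$, so $m(t_1)\ge c\varepsilon^{(d-\alpha)/2}\Av z(t_1)$. The lemma follows from \eqref{eq:conditional}.
\end{proof}

\begin{lemma}[Short scales]\label{lem:short}
For $0\le w\in H^1(\D)\cap L^\infty(\D)$ and $0<\varepsilon\le1$,
\[
\|w\|_p^p\le C\varepsilon\|\nabla w^{p/2}\|_2^2+C\|\Av w\|_p^p.
\]
\end{lemma}
\begin{proof}
Let $v=w^{p/2}$. Since $p\ge2$, we have $|w(x)-w(y)|^p\le|v(x)-v(y)|^2$. Average the inequality $w(y)\le w(x)+|w(x)-w(y)|$ over $|x-y|<\sqrt\varepsilon$ and apply Jensen's inequality. This gives
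\[
\|w\|_p^p\le C\|\Av w\|_p^p+C\varepsilon^{-d/2}\iint_{|x-y|<\sqrt\varepsilon}|v(x)-v(y)|^2\dd x\dd y.
\]
The translation estimate $\|v(\cdot+\xi)-v\|_2\le|\xi|\,\|\nabla v\|_2$ bounds the last term by $C\varepsilon\|\nabla v\|_2^2$. In case (N), we apply it to an $H^1(\R^d)$ extension of $v$ minus its mean, and use Poincar\'e's inequality.
\end{proof}

Set
\[
\kappa=\frac{(d-\alpha)(h-1)}2+\alpha(r-1)\ge0.
\]

\begin{lemma}[Energy estimate]\label{lem:energy}
The process $X=1+\sum_{i=1}^N\|u_i\|_p^p$ satisfies
\[
\E\sup_{t\le T\wedge\sigma_K}X(t)\le CL^{h-1}(KL^\kappa)^p.
\]
\end{lemma}
\begin{proof}
The paths of $u$ are bounded on $[0,T]$, so the variational It\^o formula \cite{Kr13} applies to $\|u_i\|_p^p$ after localization. The term containing $A$ cancels the It\^o correction of $b_k\cdot\nabla u_i$, and $\int_\D u_i^{p-1}b_k\cdot\nabla u_i\dd x=0$. We obtain
\begin{align*}
\mathrm d\|u_i\|_p^p={}&p(p-1)\int_\D u_i^{p-2}\Bigl[-D_i|\nabla u_i|^2+\sum_kg^L_{ik}\,b_k\cdot\nabla u_i+\frac12\|g_i^L\|_{\ell^2}^2\Bigr]\dd x\dd t\\
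&+p\int_\D u_i^{p-1}f_i^L\dd x\dd t+p\sum_k\int_\D u_i^{p-1}g_{ik}^L\dd x\dd W^k_t.
\end{align*}
The bracket is at most $-\frac12D_i|\nabla u_i|^2+C\|g_i^L\|_{\ell^2}^2$. Put
\[
\Lambda=L^{h-1}\ge L^{2r-2},\qquad\mathcal D=\sum_i\|\nabla u_i^{p/2}\|_2^2.
\]
By \eqref{eq:truncated} and $\|z\|_p^p\le CX$, there is a local martingale $\mathcal N$ starting at zero such that
\[
\mathrm dX+c_1\mathcal D\dd t\le C_1\Lambda X\dd t+\mathrm d\mathcal N,\qquad\mathrm d[\mathcal N]\le C\Lambda X^2\dd t.
\]
Estimate \eqref{eq:holder} gives $\E\sup_{t\le T}X<\infty$, so $\mathcal N$ is a martingale.

Lemma~\ref{lem:short} and $\Av z\ge c$ imply $X\le C_2\varepsilon\mathcal D+C\|\Av z\|_p^p$. Choose
\[
\varepsilon=\frac1\Lambda\min\Bigl\{1,\frac{c_1}{C_2(C_1+1)}\Bigr\}.
\]
Then $(C_1+1)\Lambda X\le c_1\mathcal D+C\Lambda\|\Av z\|_p^p$, and hence
\begin{equation}\label{eq:absorbed}
\mathrm dX+\Lambda X\dd t\le C\Lambda\|\Av z\|_p^p\dd t+\mathrm d\mathcal N.
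\end{equation}
Let $\sigma=T\wedge\sigma_K$. For this $\varepsilon$, Lemma~\ref{lem:long} gives
\[
\E\int_0^\sigma\|\Av z\|_p^p\dd t\le C(KL^\kappa)^p.
\]
Taking expectations in \eqref{eq:absorbed}, we find $\Lambda\,\E\int_0^\sigma X\dd t\le C\Lambda(KL^\kappa)^p$. The Burkholder--Davis--Gundy inequality then yields
\[
\E\sup_{t\le\sigma}|\mathcal N|
\le C\,\E\Bigl(\sup_{t\le\sigma}X\cdot\Lambda\int_0^\sigma X\dd t\Bigr)^{1/2}
\le\frac12\E\sup_{t\le\sigma}X+C\Lambda(KL^\kappa)^p.
\]
Integrating \eqref{eq:absorbed} and taking the supremum over $t\le\sigma$ completes the proof.
\end{proof}

\subsection{Nonexplosion and tail bounds}
\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $0<\lambda<1-\kappa_*$. Choose $\alpha<\alpha_*$ so close to $\alpha_*$ that $\lambda+\kappa<1$, and put $K=L^\lambda$ for large $L$. Averaging over balls of radius $\ell\le1$ gives
\[
\|w\|_\infty\le C\ell^{-d/p}\|w\|_p+\ell^{1/4}\|w\|_{C^{1/4}}.
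\]
Take $\ell=L^{-4h}$. By \eqref{eq:holder} and Lemma~\ref{lem:energy},
\[
\E\sup_{t\le T\wedge\sigma_K}\|u^L(t)\|_\infty^p
\le CL^{4dh}L^{h-1}L^{(\lambda+\kappa)p}+C.
\]
On $\{\tau_L\le T\wedge\sigma_K\}$ the supremum is at least $L^p$. Therefore
\begin{equation}\label{eq:final}
\Prob(\tau_L\le T)\le\Prob(\sigma_K\le T)+CL^{(4d+1)h-(1-\lambda-\kappa)p}.
\end{equation}
Since $p$ may be taken arbitrarily large, the last term can be made smaller than any prescribed negative power of $L$. Lemma~\ref{lem:mass} now gives $\Prob(\tau_L\le T)\le CL^{-\lambda}$.

As $\tau_L\le\zeta$, we conclude that $\Prob(\zeta\le T)=0$ for every $T$. Thus the solution of Proposition~\ref{prop:local} is global, and it satisfies \eqref{eq:tail}. The same proposition gives nonnegativity and uniqueness.

If $r=1$, then Lemma~\ref{lem:mass} and \eqref{eq:final} show that $\Prob(\tau_L\le T)$ decays faster than every power of $L$. Integrating the tail proves \eqref{eq:moments}.
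\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quadratic}]
For $h=2$, condition \eqref{eq:subcritical} is
\[
r-1<\frac{\alpha_*+2-d}{2\alpha_*}.
\]
The right-hand side is positive by Proposition~\ref{prop:alpha}(ii). It equals $1/2$ for $d=2$ and is smaller for $d\ge3$, so $h\ge2r-1$ in (ii) and (iii). For $d=1$ and $h=3$, we have $\kappa_*=1+\alpha_*(r-2)$, which is less than $1$ exactly when $r<2$.
\end{proof}

\section{Blow-up above the critical exponent}\label{sec:blowup}
\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Put $\beta=1/(h-1)$. The assumption $h>h_*$ means that $d-2\beta>\alpha_*$. Define
\[
\mathcal B_i=D_i\Delta-\tfrac12y\cdot\nabla-\beta,\qquad i=1,2.
\]
If $s=T-t$ and $v(t,x)=s^{-\beta}V(x/\sqrt s)$, then
\begin{equation}\label{eq:similarity}
\partial_tv-D_i\Delta v=-s^{-\beta-1}(\mathcal B_iV)(x/\sqrt s).
\end{equation}
We will construct positive profiles with $\mathcal B_1V_1+\mathcal B_2V_2\ge0$.

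\emph{Step 1: an effective diffusion coefficient.}
For a measurable radial function $D(y)$ with values in $[D_-,D_+]$, let
\[
e_D(y)=\exp\int_0^{|y|}\frac{\rho}{2D(\rho)}\dd\rho,\qquad\mathcal L_D=D\Delta+\tfrac12y\cdot\nabla.
\]
Then $\diver(e_D\nabla\Psi)=(e_D/D)\mathcal L_D\Psi$.

Choose $\alpha\in(\alpha_*,d-2\beta)$. By \eqref{eq:critical}, $\Phi_\alpha$ has a first zero $R$. By \eqref{eq:ode}, the function $\Phi=\Phi_\alpha(|\cdot|)$ satisfies $\mathcal L_{D^0}\Phi=-\frac\alpha2\Phi$ for a measurable radial $D^0$ with values in $\{D_-,D_+\}$. Hence the quotient
\[
\int_{B_R}e_D|\nabla\Phi|^2\dd y\Big/\int_{B_R}\frac{e_D}D\Phi^2\dd y
\]
equals $\alpha/2<d/2-\beta$ when $D=D^0$. Approximate $D^0$ almost everywhere by smooth radial functions that take values in $[D_-,D_+]$ and are constant near the origin. By dominated convergence, the quotient is less than $d/2-\beta$ for one of them, which we call $D$.

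The principal Dirichlet eigenvalue $\mu$ of $-\mathcal L_D$ in $B_R$ therefore satisfies $0<\mu<d/2-\beta$. Its eigenfunction $\Psi\in C^\infty(\overline B_R)$ is positive in $B_R$, and $\nabla\Psi\ne0$ on $\partial B_R$ by Hopf's lemma.

\emph{Step 2: a compactly supported profile.}
For $\epsilon>0$, set $\Psi_\epsilon=\Psi e^{-\epsilon/\Psi}$ in $B_R$ and $\Psi_\epsilon=0$ elsewhere. Then $\Psi_\epsilon\in C_c^\infty(\R^d)$, and in $B_R$,
\[
\mathcal L_D\Psi_\epsilon+\Bigl(\frac d2-\beta\Bigr)\Psi_\epsilon
=e^{-\epsilon/\Psi}\Bigl[\Bigl(\frac d2-\beta-\mu\Bigr)\Psi-\mu\epsilon+\frac{\epsilon^2D|\nabla\Psi|^2}{\Psi^3}\Bigr].
\]
The first two terms in the bracket have positive sum unless $\Psi\le C\epsilon$. For small $\epsilon$, such points lie near $\partial B_R$, and there the third term is at least $c/\epsilon$. Fix $\epsilon$ so small that the bracket is positive throughout $B_R$.

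Let $Z=e_D\Psi_\epsilon/D$, and split it as
\[
Z_1=\frac{D_2-D}{D_2-D_1}Z\ge0,\qquad Z_2=\frac{D-D_1}{D_2-D_1}Z\ge0.
\]
Then $Z_1+Z_2=Z$ and $D_1Z_1+D_2Z_2=DZ$. Since $\nabla(DZ)-\frac12yZ=e_D\nabla\Psi_\epsilon$,
\begin{equation}\label{eq:core}
\mathcal B_1Z_1+\mathcal B_2Z_2=\Delta(DZ)-\tfrac12y\cdot\nabla Z-\beta Z
=\frac{e_D}D\Bigl[\mathcal L_D\Psi_\epsilon+\Bigl(\frac d2-\beta\Bigr)\Psi_\epsilon\Bigr].
\end{equation}
This is positive in $B_R$ and zero outside.

\emph{Step 3: a positive tail.}
For $\rho=|y|>0$ and $j\ge0$,
\begin{equation}\label{eq:powers}
\mathcal B_i\rho^{-2\beta-2j}=j\rho^{-2\beta-2j}+D_i(2\beta+2j)(2\beta+2j+2-d)\rho^{-2\beta-2j-2}.
\end{equation}
For $\rho\ge R/2$, set
\[
\Theta=\rho^{-2\beta}+k_1\rho^{-2\beta-2}+k_2\rho^{-2\beta-2d}.
\]
Choose $k_1>0$ so that $\mathcal B_1+\mathcal B_2$, applied to the first two terms, is positive for large $\rho$. For $j=d$, the right-hand side of \eqref{eq:powers} is positive everywhere. A large $k_2$ therefore gives $(\mathcal B_1+\mathcal B_2)\Theta\ge0$ for all $\rho\ge R/2$.

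Extend $\Theta$ to a smooth positive function on $\R^d$, and put $V_i=\Theta+k_3Z_i$. The expression \eqref{eq:core} has a positive lower bound on $B_{R/2}$. Hence, for large $k_3$,
\begin{equation}\label{eq:profiles}
\mathcal B_1V_1+\mathcal B_2V_2\ge0,\qquad
V_i\simeq(1+\rho^2)^{-\beta},\qquad
|\mathcal B_iV_i|\le C(1+\rho^2)^{-\beta-1}.
\end{equation}
Here $\simeq$ denotes a two-sided bound with positive constants.

\emph{Step 4: localization.}
After a translation, assume that $0\in\D$. Let $\chi$ be a smooth function with values in $[0,1]$ that equals $1$ near $0$ and is supported in a small ball in $\D$. Put
\[
v_i=s^{-\beta}V_i(x/\sqrt s),\qquad u_i=\chi v_i+1+k_4(T-t),\qquad F_i=\partial_tu_i-D_i\Delta u_i.
\]
For $|x|\ge R\sqrt s$,
\[
v_i=|x|^{-2\beta}+k_1s|x|^{-2\beta-2}+k_2s^d|x|^{-2\beta-2d}.
\]
Thus $u_i$ is smooth on $([0,T]\times\overline\D)\setminus\{(T,0)\}$, and the terms of $F_i$ that contain derivatives of $\chi$ are bounded. The boundary conditions hold because $u_i$ is constant in space outside the support of $\chi$. By \eqref{eq:similarity} and \eqref{eq:profiles}, we have $F_1+F_2\le0$ for large $k_4$.

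With $\varrho=T-t+|x|^2$, the same formulas give
\[
u_i\simeq\varrho^{-\beta},\qquad|F_i|\le C\varrho^{-\beta-1}=C\varrho^{-\beta h}.
\]
Therefore the functions $\gamma_i=F_i/(u_1u_2)^{h/2}$, extended by zero where they are undefined, are bounded and have nonpositive sum. The pair $(u_1,u_2)$ solves \eqref{eq:example}, and $u_i(t,0)\to\infty$ as $t\uparrow T$. Since $h>2$, the reactions satisfy \ref{H1}--\ref{H3}, so this is the unique solution.

\emph{Step 5: an autonomous conservative system.}
On the torus, add the $2d$ species
\[
2+e^{-D_1t}\cos x_j,\qquad2+e^{-D_1t}\sin x_j,\qquad j=1,\dots,d,
\]
which have diffusion coefficient $D_1$ and zero reaction. Together they define a bi-Lipschitz embedding $w:[0,T]\times\T^d\to\R_+^{2d}$.

Let $\psi:[0,\infty)\to[0,1]$ be smooth, zero near $0$, and equal to $1$ on $[\inf u_1\varrho^\beta,\infty)$. The formula
\[
\Gamma_i\bigl(w(t,x),\xi\bigr)=\gamma_i(t,x)\,\psi\bigl(\xi\varrho(t,x)^\beta\bigr),\qquad\xi\ge0,
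\]
defines bounded functions on a closed subset of $\R^{2d+1}$. They are locally Lipschitz, because for bounded $\xi$ the right-hand side vanishes near $(T,0)$. Extend them to bounded locally Lipschitz functions on $\R^{2d+1}$. Then replace $\Gamma_2$ by $\min\{\Gamma_2,-\Gamma_1\}$, which changes nothing on the original set.

The functions $u_1,u_2$ solve the equations with the autonomous reactions $f_i=\Gamma_i(w,u_1)(u_1u_2)^{h/2}$. Finally, add one species with diffusion coefficient $D_1$, initial value $1$ and reaction $-f_1-f_2\ge0$. The resulting system has all the stated properties.
\end{proof}

\appendix
\section{The profile equation}\label{app:ode}
Problem \eqref{eq:ode} is equivalent to $\Phi(0)=1$ and
\[
\Phi'(\rho)=-\frac12\int_0^\rho(\xi/\rho)^{d-1}H\bigl(\alpha\Phi(\xi)+\xi\Phi'(\xi)\bigr)\dd\xi.
\]
Since $H$ is Lipschitz, this Volterra equation has a unique global solution. The solution depends continuously on $(\alpha,1/D_+)$ in $C^1_{\rm loc}$, also at the limiting value $1/D_+=0$. Both $\Phi'/\rho$ and $\Phi''$ tend to $-\alpha/(2dD_-)$ as $\rho\downarrow0$, so $\Phi(|\cdot|)\in C^2(\R^d)$. By uniqueness, the zeros of $\Phi$ are simple. Having a zero is therefore an open condition on the parameters.

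Before the first zero, put
\[
Q=Q_\alpha=-\frac{\rho\Phi_\alpha'}{\Phi_\alpha},\qquad\bar Q=\frac{\rho^2}{2D_+}.
\]
Then
\begin{equation}\label{eq:riccati}
\rho Q'=Q(Q+2-d)+\frac{\rho^2}2H(\alpha-Q),\qquad
Q=\frac{\alpha\rho^2}{2dD_-}+o(\rho^2)\quad\text{as }\rho\downarrow0.
\end{equation}
The last term of the equation is at least $\bar Q(\alpha-Q)$, with equality when $Q\ge\alpha$. The function $Q$ stays positive, and $\Phi_\alpha$ has a zero exactly when $Q$ blows up at a finite radius.

The right-hand side of the equation is strictly increasing in $\alpha$. Hence $Q_\alpha<Q_{\alpha'}$ for $\alpha<\alpha'$, and $\Phi_\alpha>0$ for every $\alpha<\alpha_*$. We will also use that no positive function satisfies $\rho E'\ge cE^2$ on a half-line.

\begin{proof}[Proof of Proposition~\ref{prop:alpha}]
Rescaling $\rho$ shows that only $d$ and $D_+/D_-$ matter.

(i) Let $\alpha<dD_-/D_+$. Then $Q<\bar Q$ near $0$. At a first contact we would have
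\[
\rho(Q-\bar Q)'=\bar Q\bigl[\bar Q+D_+H(\alpha-\bar Q)-d\bigr]\le\bar Q\,(\alpha D_+/D_--d)<0,
\]
which is impossible. Thus $Q<\bar Q$ everywhere, and $\alpha_*\ge dD_-/D_+$.

Now let $\alpha\ge d$ and $\alpha>dD_-/D_+$. Then $E=Q-\bar Q$ is positive near $0$, and
\[
\rho E'\ge Q(Q+2-d)+\bar Q(d-Q)-2\bar Q=E(E+\bar Q+2-d).
\]
So $E$ stays positive, and $\rho E'\ge E^2$ for large $\rho$. Hence $\Phi_\alpha$ has a zero, which proves $\alpha_*\le d$. If $D_-<D_+$, the argument includes $\alpha=d$, and openness gives $\alpha_*<d$.

(ii) For $d\le2$ this follows from (i). For $\alpha<d$, the right-hand side of \eqref{eq:riccati} at $Q=d$ equals $2d-\bar Q(d-\alpha)$. Consequently,
\begin{equation}\label{eq:barrier}
Q(\rho_1)<d\ \text{ and }\ \bar Q(\rho_1)(d-\alpha)>2d
\quad\Longrightarrow\quad Q<d\ \text{ on }[\rho_1,\infty).
\end{equation}
Let $d\ge3$. For $\alpha=d-2$, the constant $d-2$ solves the differential equation in \eqref{eq:riccati}, so $Q_{d-2}<d-2$ everywhere. The hypotheses of \eqref{eq:barrier} then hold if $\bar Q(\rho_1)=2d$. By continuous dependence they also hold for slightly larger $\alpha$, so $\alpha_*>d-2$.

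(iii) Take $D_-=1$ and $(d-2)_+<\alpha_0<\alpha$. For $1/D_+=0$, the equation becomes
\[
\rho Q'=Q(Q+2-d)+\tfrac12\rho^2(\alpha-Q)_+.
\]
The solution cannot stay in $[0,\alpha_0]$, since then $\rho Q'\to\infty$. Once $Q>\alpha_0$, we have $\rho Q'\ge cQ^2$, so $\Phi_\alpha$ has a zero. By openness, $\alpha_*\le\alpha$ for all large $D_+$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:profile}]
\emph{Step 1: $Q=Q_\alpha$ is bounded.}
Choose $\alpha'\in(\alpha,\alpha_*)$, so that $E=Q_{\alpha'}-Q$ is positive and global. Suppose that $Q\ge\bar Q/2+d$ for all large $\rho$. Then, for these $\rho$,
\[
\rho E'=E(E+2Q+2-d-\bar Q)+\bar Q(\alpha'-\alpha)\ge E^2,
\]
which is impossible. Thus there are arbitrarily large $\rho_1$ with $Q(\rho_1)<B:=\bar Q(\rho_1)/2+d$. For $\rho\ge\rho_1$, the right-hand side of \eqref{eq:riccati} at $Q=B$ is at most
\[
B(B+2-d)-2(B-d)(B-\alpha).
\]
This is negative if $\rho_1$ is large. Hence $Q<B$ on $[\rho_1,\infty)$.

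\emph{Step 2: asymptotics.}
Let $S=\rho^2(Q-\alpha)$. For some $D(\rho)\in\{D_-,D_+\}$,
\[
\rho S'=\rho^2Q(Q+2-d)-\Bigl(\frac{\rho^2}{2D(\rho)}-2\Bigr)S.
\]
If $\rho^2\ge8D_+$, the coefficient in parentheses is at least $\rho^2/(4D_+)$. In that range, $|S|$ decreases whenever it exceeds $4D_+\sup|Q(Q+2-d)|$. Therefore $|Q-\alpha|\le C\rho^{-2}$, and integration gives $\Phi_\alpha\simeq(1+\rho^2)^{-\alpha/2}$. This is \eqref{eq:P-size}. Finally,
\[
\frac{\Phi_\alpha'}{\rho\Phi_\alpha}=-\frac Q{\rho^2},\qquad
\frac{\Phi_\alpha''}{\Phi_\alpha}=\frac{(d-1)Q}{\rho^2}-\frac12H(\alpha-Q)
\]
are both bounded in absolute value by $C(1+\rho^2)^{-1}$. This proves \eqref{eq:P-derivatives}.
\end{proof}

\begin{remark}[Cubic reactions in dimension three]\label{rem:cubic}
Let $d=3$ and $\alpha=2$. Until $Q$ reaches $2$, we have $\Phi_2=F(x)/x$, where $x=\rho/(2\sqrt{D_-})$ and $F(x)=e^{-x^2}\int_0^xe^{\xi^2}\dd\xi$ is Dawson's function. The value $2$ is reached at the first positive zero $x_0\approx1.502$ of $(xF)'$. Afterwards $Q>2$, and $E=Q-1-\bar Q$ solves $\rho E'=EQ$, starting from $1-2x_0^2D_-/D_+$.

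If this value is positive, then $Q$ blows up, so $\alpha_*<2$. If it is negative, then $|E|\le\bar Q$, which forces $Q<5/2$ at arbitrarily large radii. In that case \eqref{eq:barrier} and continuous dependence give $\alpha_*>2$. Thus $h_*>3$ when $D_+/D_-<2x_0^2\approx4.51$, and $h_*<3$ when $D_+/D_->2x_0^2$.
\end{remark}

\section{Construction of the local solution}\label{app:local}
\begin{proof}[Proof of Proposition~\ref{prop:local}]
\emph{Step 1: the truncated system.}
The coefficients $f_i^L$ and $g_i^L$ are globally Lipschitz in $u$. They are bounded by $CL^h$, since $r\le h$. For $w\in H^1(\D)$ and $G\in L^2(\D;\ell^2)$, the definition of $A$ gives
\begin{equation}\label{eq:coercive}
-2\langle(D_iI+A)\nabla w,\nabla w\rangle+\sum_k\|b_k\cdot\nabla w+G_k\|_2^2
\le-D_i\|\nabla w\|_2^2+C\|G\|_{L^2(\D;\ell^2)}^2.
\end{equation}
The truncated system is therefore coercive and weakly monotone in the triple $H^1\subset L^2\subset(H^1)'$. By \cite[Theorem~4.2.4]{LR}, it has a unique solution with paths in $C([0,T];L^2)\cap L^2(0,T;H^1)$ for every $T$. Applying Lemma~\ref{lem:linear} to each component gives continuity and \eqref{eq:holder}.

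\emph{Step 2: positivity.}
On $\{u_i^L<0\}$, the $i$th component of $\pi_Lu^L$ is zero. Hence $f_i^L\ge0$ and $g_i^L=0$ there. Apply It\^o's formula to the squared $L^2$ norm of the negative part \cite{Kr13}. The transport martingale vanishes, and its It\^o correction cancels the term containing $A$. Thus
\[
\mathrm d\|(u_i^L)_-\|_2^2=-2D_i\|\nabla(u_i^L)_-\|_2^2\dd t-2\langle f_i^L,(u_i^L)_-\rangle\dd t\le0,
\]
and $u_i^L\ge0$.

\emph{Step 3: consistency and uniqueness.}
Apply \eqref{eq:coercive} to the difference of two solutions and use Gronwall's inequality. This shows that a process which solves the truncated system up to a stopping time agrees with $u^L$ up to that time. In particular, for $L'>L$ we have $u^{L'}=u^L$ up to time $\tau_L$, and $\tau_L\le\tau_{L'}$. Since $\pi_Lu^L=u^L$ before $\tau_L$, the $u^L$ patch together to a local solution with lifetime $\zeta$.

For the same reason, any other local solution agrees with $u$ as long as both exist. It cannot extend beyond $\zeta$, because on $\{\zeta<\infty\}$ we have $\|u(\tau_L)\|_\infty=L\to\infty$.
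\end{proof}

\end{document}
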